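# Heat kernel estimates and their stability under percolation for symmetric jump processes on graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a volume doubling graph whose simple random walk satisfies Gaussian or sub-Gaussian estimates, and delete each possible jump of a symmetric Markov chain independently with probability $1-p$. For nearest neighbour jumps, we prove that two-sided heat kernel estimates persist on the infinite cluster for some $p<1$ if and only if the graph satisfies a weak isoperimetric inequality. For jumping kernels with general mixed polynomial growth, they persist for every $p>0$. In both cases they hold, without logarithmic loss, after a random time with stretched exponential tails. As applications we obtain sub-Gaussian estimates for percolation on all generalized Sierpinski carpet graphs for $p$ near $1$, and Gaussian estimates on all transitive graphs of polynomial growth for $p>p_c$.

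## 1. Introduction

Heat kernel estimates are stable under bounded perturbations of a Dirichlet form. For sub-Gaussian estimates this is due to Barlow and Bass [BB2], and for stable-like estimates see Chen, Kumagai and Wang [CKW1]. Bae, Kang, Kim and Lee [BKKL] (see also [CKW2]) treated jumping kernels
$$J(x,y)\asymp \frac1{V(x,d(x,y))\,\psi(d(x,y))}\tag{1.1}$$
of arbitrary polynomial order. If the space carries a diffusion with time scale $F$, they showed that the jump process has time scale
$$\Phi(r)=F(r)\Big/\int_0^r\frac{dF(s)}{\psi(s)}.\tag{1.2}$$
Eriksson-Bique [EB] and Murugan [Mu] recently replaced the cutoff Sobolev inequalities of this theory by capacity bounds.

These stability theorems require comparable forms. They do not cover the most basic degenerate perturbation, the random deletion of jumps. On $\mathbb Z^d$, Barlow [B1] proved that Gaussian estimates survive on supercritical percolation clusters. Sapozhnikov [S] extended this to correlated models, and Barlow and Chen [BC] gave deterministic criteria for Gaussian bounds on locally irregular graphs. Chen, Kumagai and Wang [XCKW] treated degenerate stable-like kernels of index less than $2$.

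In these random models, the Poincaré inequality comes from Euclidean isoperimetry or from macroscopic jumps, and the cutoff functions are Lipschitz. Neither tool gives the right scale when the walk dimension exceeds $2$. On the Sierpinski carpet, $p_c<1$ has long been known [K], and uniformly elliptic anisotropic media were recently homogenized in the plane [CCQ]. We know of no two-sided heat kernel estimate for its percolation clusters.

This paper has two aims. The first is to determine exactly which graphs keep their (sub-)Gaussian estimates under percolation (Theorem 2.5). The second is to show that the estimates for the kernels (1.1) survive the deletion of any proportion of the jumps short of all of them (Theorem 2.6). No symmetry or self-similarity is assumed. For nearest neighbour jumps our range of $p$ does not reach $p_c$ on every graph, and in general it cannot (Remark 2.9).

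The main new tool is deterministic. Proposition 3.3 shows that sub-Gaussian estimates imply a weighted $L^1$ Poincaré inequality whose weight has the optimal $\ell^2$ norm and is spread over polynomially many edges. The cost of going around deleted edges then obeys a law of large numbers, so the worst defects play no role.

We use several earlier ideas. The weight plays the part of Semmes's pencil of curves. Rerouting flows around closed edges appears in [ABBP]. Cutoff functions with decaying energy are used in [BB2, An]. The renormalization in Section 6 is modelled on Teixeira's [T], and the counting argument in Lemma 5.3 on [B1]. We also use Widman's hole filling, Stampacchia's iteration and Moser's logarithmic estimate.

*Notations.* The constants $c,C$ are deterministic and may change from line to line. The exponents $\delta,\theta\in(0,1)$ may be decreased, and $\kappa\ge2$ increased, finitely many times. "Dyadic" means belonging to $\{1,2,4,\dots\}$. For a finite set $B$, we write $f_B$ for the mean of $f$ on $B$, and $\operatorname{Osc}(f;B)=|B|^{-1}\sum_B|f-f_B|$.

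## 2. Settings and Main results

### 2.1. Settings

Let $M$ be an infinite connected graph of bounded degree, with graph distance $d$. Put $B(x,r)=\{y:d(x,y)\le r\}$ and $V(x,r)=|B(x,r)|$. We assume volume doubling:
$$V(x,R)\le C(R/r)^{d_2}V(x,r),\qquad 1\le r\le R.$$
Then $r\le V(x,r)\le Cr^{d_2}$ for $r\geq 1$. Since $M$ is infinite and connected, also $V(x,R)\ge c(R/r)^{d_1}V(x,r)$ for some $d_1\in(0,d_2]$.

Let $F$ be continuous and strictly increasing, with $F(s)=s^2$ on $[0,1]$ and
$$c(R/r)^2\le F(R)/F(r)\le C(R/r)^{\gamma_2},\qquad 0<r\le R.$$
We consider symmetric kernels $J$, vanishing on the diagonal, of two types.

- **(S)** $J(x,y)\asymp \mathbf 1_{\{x\sim y\}}$. We set $\Phi=F$ and $\psi=\infty$.
- **(L)** $J$ satisfies (1.1) for $x\neq y$. Here $\psi$ is non-decreasing, $\psi(s)=s$ on $[0,1]$, and $c(R/r)^{\beta_1}\le\psi(R)/\psi(r)\le C(R/r)^{\beta_2}$ for $r\le R$, with $0<\beta_1\le\beta_2$. We define $\Phi$ by (1.2).

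By [BKKL, Section 4], $\Phi$ is strictly increasing, and for some $\alpha_1>0$,
$$\Phi\le\psi,\qquad c(R/r)^{\alpha_1}\le\frac{\Phi(R)}{\Phi(r)}\le\frac{F(R)}{F(r)}\quad(r\le R).\tag{2.1}$$
In case (L) we also have, for $r\ge1$,
$$\frac{F(r)}{\Phi(r)}\asymp\sum_{\ell\le r\text{ dyadic}}\frac{F(\ell)}{\psi(\ell)}.\tag{2.2}$$

For $R,t\ge1$ let
$$N(R,t)=R\wedge\inf\{n\in[1,R]:n\Phi(R/n)\le t\},$$
and let $N(R,t)=0$ for $R<1$. This function is non-decreasing in $R$ and non-increasing in $t$, and
$$N(R,t)\ge R/\Phi^{-1}(t)-1.\tag{2.3}$$
Writing $d=d(x,y)$, define
$$\mathcal G(a,t,x,y)=\frac1{V(x,\Phi^{-1}(t))}\wedge\left(\frac t{V(x,d)\psi(d)}+\frac{e^{-aN(ad,t/a)}}{V(x,\Phi^{-1}(t))}\right).$$
If $\Phi(r)\asymp r^\beta$ for $r\geq1$, with $\beta>1$, then $N(R,t)\asymp1\vee(R^\beta/t)^{1/(\beta-1)}$ for $t\ge R\geq1$. So the exponential is the usual sub-Gaussian factor.

**Definition 2.1.** $\mathrm{Diff}(F)$ holds if the heat kernel $q$ of the Laplacian $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$ satisfies
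$$c\,\mathcal G(a_L,t,x,y)\le q(t,x,y)\le C\,\mathcal G(a_U,t,x,y),\qquad t\ge1\vee d(x,y),$$
for some $a_L,a_U>0$, with $\mathcal G$ as in case (S).

*We assume $\mathrm{Diff}(F)$ throughout.*

Under $\mathbf P$, each unordered pair with $J(x,y)>0$ is open with probability $p$, independently of the others. Let $J^\omega=J\mathbf 1_{\rm open}$. Let $X$ be the Markov chain with jump rates $J^\omega$, and denote its law, semigroup and transition probabilities by $P^x$, $P_t$ and $p_\omega(t,x,y)$.

**Definition 2.2.** $\mathrm{QHK}(p)$ holds if there is almost surely a unique infinite cluster $\mathcal C$, and there are $a_L,a_U>0$ and random times $T_x,T_{x,y}\geq1$ with the following properties.

1. Uniformly in $x,y$, each of $\mathbf P(\mathcal C\cap B(x,r)=\emptyset)$, $\mathbf P(T_x>r)$ and $\mathbf P(T_{x,y}>r)$ is at most $Ce^{-r^\theta}$.
2. For $x,y\in\mathcal C$ and $t\ge T_x$,
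$$p_\omega(t,x,y)\le C\,\mathcal G(a_U,t,x,y).$$
3. For $x,y\in\mathcal C$,
$$p_\omega(t,x,y)\ge c\,\mathcal G(a_L,t,x,y),$$
provided $t\ge T_x\vee d(x,y)$ in case (S), and $t\ge T_{x,y}$ in case (L).

**Definition 2.3.** $\mathrm{Iso}$ holds if there are $\varepsilon,c,\kappa>0$ such that, for every ball $B=B(x,r)$ with $r\geq1$ and every $A\subset M$,
$$|\partial_{\kappa B}A|\ge c\,r^\varepsilon\,\frac{|A\cap B|\wedge|B\setminus A|}{|B|}.$$
Here $\partial_{\kappa B}A$ is the set of edges inside $\kappa B=B(x,\kappa r)$ that join $A$ to its complement.

Thus Iso says that cutting a ball into comparable parts requires some positive power of $r$ edges.

**Definition 2.4.** In case (S), let $U(x,r)$ be the event that

- (a) an open path joins $B(x,r)$ to the complement of $B(x,8r)$, and
- (b) any two vertices of $B(x,2r)$ whose clusters leave $B(x,6r)$ are joined by an open path in $B(x,6r)$.

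Local uniqueness $\mathrm{LU}(p)$ holds if $\sup_x\mathbf P(U(x,r)^c)\le Ce^{-r^\theta}$ for all integers $r\ge1$.

### 2.2. Main results

**Theorem 2.5.** *In case (S), the following are equivalent.*

1. $\mathrm{Iso}$.
2. *There is $p_0<1$ such that $\mathrm{LU}(p)$ holds for all $p\ge p_0$.*
3. *There is $p_0<1$ such that $\mathrm{QHK}(p)$ holds for all $p\ge p_0$.*
4. *$\mathrm{QHK}(p)$ holds for some $p<1$.*

**Theorem 2.6.** *In case (L), $\mathrm{QHK}(p)$ holds for every $p\in(0,1]$, with $\mathcal C=M$.*

At a fixed $p$, the only probabilistic input needed in case (S) is local uniqueness.

**Theorem 2.7.** *In case (S), $\mathrm{LU}(p)$ implies $\mathrm{QHK}(p)$.*

**Corollary 2.8.** *In case (S), $\mathrm{QHK}(p)$ holds in each of the following situations.*

1. *$V(x,r)\ge cr^\varepsilon F(r)$ for all $x$ and $r\geq 1$, with some $\varepsilon>0$, and $p$ is close to $1$.*
2. *$M$ is a generalized Sierpinski carpet graph, $F(r)=r^{d_w}$ for $r\geq1$, and $p$ is close to $1$.*
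3. *$M$ is transitive of polynomial growth, $F(r)=r^2$, and $p>p_c$.*

**Remark 2.9.** In general the range in Theorem 2.5 cannot be extended to all $p>p_c$. Add one family of diagonals to the right half of $\mathbb Z^2$. Then $p_c<1/2$, but for $p<1/2$ the infinite cluster misses large balls in the left half. We do not determine whether $\mathrm{LU}(p)$ holds for all $p>p_c$ on carpets.

## 3. A weighted Poincaré inequality

This section is deterministic. Write $\mathcal E_0(f;A)$ for the sum of $|\nabla f(e)|^2$ over the edges $e$ inside $A$, and $\mathcal E_0(f)=\mathcal E_0(f;M)$. We use the following standard consequences of volume doubling and $\mathrm{Diff}(F)$; see [GT, BB2, GHL, B2]. For $B=B(x,r)$ with $r\ge1$,
$$q(F(r),x,y)\le CV(x,r)^{-1}e^{-cd(x,y)/r}\quad\text{for all }y,\tag{3.1}$$
$$\sum_B(f-f_B)^2\le CF(r)\,\mathcal E_0(f;\kappa B),\tag{3.2}$$
$$\text{there is }\chi\text{ with }\mathbf 1_B\le\chi\le\mathbf 1_{2B}\text{ and }\mathcal E_0(\chi)\le CV(x,r)/F(r).\tag{3.3}$$
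Mean exit times from $B$ are at most $CF(r)$. If $h$ is harmonic in $B$ and $s\le r$, then
$$\operatorname*{osc}_{B(x,s)}h\le C(s/r)^\delta\operatorname*{osc}_{B(x,r+1)}h,\qquad\max_{B(x,r/4)}h^2\le C(h^2)_B.\tag{3.4}$$

**Lemma 3.1.** *Suppose $|u|\le1$ and $|\Delta u|\le1/F(r)$ on $B(y,3r)$. Then for $1\le s\le r$,*
$$\operatorname*{osc}_{B(y,s)}u\le C(s/r)^\delta,\qquad\mathcal E_0(u;B(y,s))\le C(s/r)^\delta\left(\frac{V(y,s)}{F(s)}\wedge\frac{V(y,r)}{F(r)}\right).$$

*Proof.* Let $\ell=\sqrt{sr}$. Write $u=h+v$, where $h$ is harmonic in $B(y,\ell)$ and $v$ vanishes outside this ball. The exit time bound gives
$$|v|\le C\frac{F(\ell)}{F(r)},\qquad\mathcal E_0(v)=-\langle v,\Delta u\rangle\le C\frac{F(\ell)V(y,r)}{F(r)^2}.\tag{3.5}$$
With (3.4), this proves the oscillation bound.

Let $o$ be the oscillation of $u$ on $B(y,3s)$. Testing $\Delta u$ against $\chi^2(u-u(y))$, with $\chi$ from (3.3), gives
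$$\mathcal E_0(u;B(y,s))\le CV(y,s)\big(o^2/F(s)+o/F(r)\big).$$
This yields the first energy bound. In particular $\mathcal E_0(u;B(y,r))\le CV(y,r)/F(r)$.

For the second, put $e(\sigma)=\mathcal E_0(h;B(y,\sigma))$ and $A=12\kappa$. Let $1\le\sigma\le\ell/A$, and let $\chi$ be the cutoff for $B(y,\sigma)$. The identity $\mathcal E_0(h,\chi(h-h(y)))=0$ gives
$$e(\sigma)\le\Big(\operatorname*{osc}_{B(y,3\sigma)}h\Big)\,\mathcal E_0(\chi)^{1/2}\big(e(3\sigma)-e(\sigma)\big)^{1/2}.$$
By (3.2)–(3.4), the product of the first two factors is at most $Ce(A\sigma)^{1/2}$. Hence $e(\sigma)^2\le Ce(A\sigma)(e(A\sigma)-e(\sigma))$, which forces $e(\sigma)\le(1-c)e(A\sigma)$. Iterating,
$$e(s)\le C(s/\ell)^\delta e(\ell)\le C(s/\ell)^\delta V(y,r)/F(r).$$
Combining this with (3.5) and decreasing $\delta$ finishes the proof. ∎

For a function $\varphi$, define the measure $\nu_\varphi(y)=\sum_zJ(y,z)(\varphi(y)-\varphi(z))^2$.

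**Lemma 3.2.** *For $x\in M$ and $R\ge1$ there is $\varphi$ with $\mathbf 1_{B(x,cR)}\le\varphi\le\mathbf 1_{B(x,R)}$ and*
$$\nu_\varphi(B(y,s))\le C(s/R)^\delta\,V(y,s)/\Phi(s),\qquad y\in M,\ 1\le s\le R.$$

*Proof.* For bounded $R$ take $\varphi=\mathbf 1_{\{x\}}$. Otherwise let $r=R/K$, $t=F(r)$ and
$$u=\frac{V(x,r)}t\int_t^{2t}q(s,x,\cdot)\,ds.$$
Then $|u|+F(r)|\Delta u|\le C$, and $u\ge2c_0$ on $B(x,r)$. For a large constant $K$, also $u\le c_0$ outside $B(x,R)$. Put $\varphi=(u/c_0-1)^+\wedge1$. Lemma 3.1 proves the claim in case (S).

In case (L), (3.2) shows that jumps of length in $(\ell/2,\ell]$, with $\ell\le s$ dyadic, contribute at most
$$C\frac{F(\ell)}{\psi(\ell)}\,\mathcal E_0(\varphi;B(y,Cs)).$$
Sum these using (2.2) and the bound for case (S). By the oscillation bound, the longer jumps contribute at most
$$CV(y,s)\sum_{\ell>s\text{ dyadic}}\frac{(\ell/R)^\delta}{\psi(\ell)}\le C(s/R)^\delta\frac{V(y,s)}{\psi(s)}$$
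once $\delta<\beta_1$. Finally use $\Phi\le\psi$. ∎

Define
$$Df(x)=\sum_{y\sim x}|f(x)-f(y)|,\qquad D_\ell f(x)=\frac1{V(x,6\ell)}\sum_{y\in B(x,6\ell)}|f(x)-f(y)|.$$

**Proposition 3.3.** *Let $B$ be a ball of radius $r\ge1$, and let $V=|B|$.*

(i) *There is a weight $w$ on $\kappa B$ with $V^{-1}\le w\le Cr^{-\delta}$ and $\sum w\le C$ such that, for all $f$,*
$$\operatorname{Osc}(f;B)\le C\Big(\frac{F(r)}V\Big)^{1/2}\sum_{x\in\kappa B}\sqrt{w(x)}\,Df(x).\tag{3.6}$$

(ii) *For each $\ell\in[1,r]$ there is $w_\ell\geq0$ on $2\kappa B$ with $w_\ell\le Cr^{-\delta}$ and $\sum w_\ell\le C$ such that, for all $f$,*
$$\operatorname{Osc}(f;B)\le C\Big(\frac{F(r)}{VF(\ell)}\Big)^{1/2}\sum_{x\in2\kappa B}\sqrt{w_\ell(x)}\,D_\ell f(x).\tag{3.7}$$

*Proof.* (i) Let $t=2^m$ be the least dyadic number exceeding $2F(2r)+4r$. For $x\in B$ put $G_x=\int_0^tq(s,x,\cdot)\,ds$. By $\mathrm{Diff}(F)$, there is $a\asymp t/V$ such that $G_x\ge2a$ and $q(t,x,\cdot)\ge c/V$ on $B$. By (3.1), $G_x\le a$ outside $(\kappa-1)B$ if $\kappa$ is large. For times $s\le1$ we use $q(s,\cdot,\cdot)\le Cq(1,\cdot,\cdot)$.

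The function $H=(G_x-a)^+$ satisfies
$$\Delta H\ge\mathbf 1_{\{H>0\}}\Delta G_x=\mathbf 1_{\{H>0\}}\big(q(t,x,\cdot)-\mathbf 1_{\{x\}}\big).$$
Multiply by the non-negative function $|f-f(x)|$, which vanishes at $x$, and sum by parts:
$$\frac cV\sum_{y\in B}|f(y)-f(x)|\le\sum_{e\subset\kappa B}|\nabla G_x(e)|\,|\nabla f(e)|.$$
Averaging over $x\in B$ gives
$$\operatorname{Osc}(f;B)\le C\sum_{e\subset\kappa B}g(e)|\nabla f(e)|,\qquad g=\frac1V\sum_{x\in B}|\nabla G_x|.\tag{3.8}$$

We estimate $g$ one scale at a time. Split $G_x=\sum_{j=0}^mK_{j,x}$ according to the time intervals $[0,1]$ and $[2^{j-1},2^j]$, $1\le j\le m$. Let $r_j=F^{-1}(2^j)$ and $g_j=V^{-1}\sum_{x\in B}|\nabla K_{j,x}|$. Since $\Delta K_{j,x}$ is a difference of two heat kernels, (3.1) gives
$$2^{-j}K_{j,x}+|\Delta K_{j,x}|\le CV(y,r_j)^{-1}e^{-cd(x,y)/r_j}\quad\text{on }B(y,3r_j).$$
The right side has bounded sum over $x$. By Lemma 3.1 and Minkowski's inequality,
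$$\sum_{e\subset B(y,s)}g_j(e)^2\le C\Big(\frac s{r_j}\Big)^\delta\frac{F(r_j)V(y,r_j)}{V^2},\qquad1\le s\le r_j.$$
Taking $s=r_j$ and covering $\kappa B$ gives $\sum_{e\subset\kappa B}g_j^2\le CF(r_j)/V$. Taking $s=1$ gives $g_j^2\le Cr_j^{-\delta}F(r_j)/V$ on $\kappa B$. Both bounds grow geometrically in $j$, so
$$\sum_{e\subset\kappa B}g^2\le C\frac{F(r)}V,\qquad\max_{e\subset\kappa B}g^2\le Cr^{-\delta}\frac{F(r)}V.$$
By (3.8), we may take $w(x)=V^{-1}+\frac V{F(r)}\sum_{x\in e\subset\kappa B}g(e)^2$.

(ii) Take a maximal $\ell$-separated set $\{z_i\}$ and let $B_i=B(z_i,\ell)$. Normalizing the cutoffs (3.3) gives a partition of unity $\chi_i$, supported in $2B_i$, with $\mathcal E_0(\chi_i)\le C|B_i|/F(\ell)$. Put $f_\ell=\sum_if_{B_i}\chi_i$. Then $|f-f_\ell|\le CD_\ell f$.

On edges meeting $B_i$ we have $\nabla f_\ell=\sum_j(f_{B_j}-f_{B_i})\nabla\chi_j$, where only the boundedly many $j$ with $d(z_i,z_j)\le4\ell$ occur. For these $j$, $|f_{B_j}-f_{B_i}|\le C(D_\ell f)_{B_i}$. Extend $w$ by zero. By Cauchy–Schwarz,
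$$\sum_{B_i}\sqrt w\,Df_\ell\le C\Big(\frac{w(B_i)}{|B_i|F(\ell)}\Big)^{1/2}\sum_{B_i}D_\ell f.$$
Apply (i) to $f_\ell$ and set $w_\ell(x)=w(B(x,2\ell))/V(x,\ell)$. The error $V^{-1}\sum_B|f-f_\ell|$ is also bounded by the right side of (3.7), since $w_\ell\ge1/V$ on $B$. ∎

## 4. Poincaré inequality on the cluster

*In Sections 4 and 5 we assume either (L) with $p>0$, or (S) with $\mathrm{LU}(p)$.*

We say that a property of $(x,r)$ holds **eventually** if it holds for all $r\ge R_x$, where $\sup_x\mathbf P(R_x>r)\le Ce^{-r^\theta}$. Since volumes grow polynomially, a union bound gives the following principle, which we use without comment.

> If a property holds eventually and $\eta>0$, then eventually in $(x,r)$ it holds at all $(y,s)$ with $y\in B(x,r^{1/\eta})$ and $s\ge r^\eta$.

### 4.1. Detours

In case (S), let $\rho(x)$ be the least dyadic number such that $U(x,r)$ holds for all dyadic $r\ge\rho(x)$. By (b), the paths given by (a) at consecutive scales are joined. So $B(x,\rho(x))$ meets an infinite cluster $\mathcal C$, which is unique by (b). If $x\notin\mathcal C$, its cluster lies in $B(x,6\rho(x))$.

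Let $\pi(x)$ be a point of $\mathcal C$ nearest to $x$. For $x\sim y$ put $\rho(x,y)=\rho(x)\vee\rho(y)$. By (b),
$$\pi(x)\text{ and }\pi(y)\text{ are joined by an open path in }B(x,6\rho(x,y)).\tag{4.1}$$

In case (L), for $x\neq y$ let $\rho(x,y)$ be the least dyadic $r$ such that $xz$ and $zy$ are both open for some $z\in B(x,r)\setminus\{x,y\}$. Then $\mathbf P(\rho(x,y)>r)\le(1-p^2)^{r-1}$ for dyadic $r$. Hence $\mathcal C=M$, and we let $\pi$ be the identity.

In both cases $\rho(x,y)$ has uniform stretched exponential tails. For $u:\mathcal C\to\mathbb R$ write $\bar u=u\circ\pi$ and
$$\mathcal E(u;A)=\frac12\sum_{x,y\in A\cap\mathcal C}J^\omega(x,y)(u(x)-u(y))^2,\qquad\mathcal E(u)=\mathcal E(u;M).$$
Fix $b=3d_2+\gamma_2+\beta_2+1$, with $\beta_2=0$ in case (S). Sums involving $\rho(x,y)$ run over pairs with $J(x,y)>0$.

**Lemma 4.1.** *For every ball $B$ of radius $r\geq1$,*
$$\sum_{x,y\in B:\ \rho(x,y)\le r}\rho(x,y)^{-b}J(x,y)(\bar u(x)-\bar u(y))^2\le C\,\mathcal E(u;7B).$$

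*Proof.* Write $\rho=\rho(x,y)$. In case (S), the path in (4.1) may be taken of length at most $C\rho^{d_2}$, so
$$(\bar u(x)-\bar u(y))^2\le C\rho^{d_2}\mathcal E(u;B(x,6\rho)).$$
An open edge $e$ therefore receives total coefficient at most $C\sum_x(1+d(x,e))^{d_2-b}\le C$.

In case (L), use $(u(x)-u(y))^2\le2(u(x)-u(z))^2+2(u(z)-u(y))^2$ together with
$$J(x,z)\ge c\rho^{-d_2-\beta_2},\qquad J(z,y)\ge c\rho^{-d_2-\beta_2}J(x,y).$$
The energy of an open pair $xz$ receives coefficient at most $C\sum_yJ(x,y)\le C$. That of an open pair $zy$ receives at most $C\sum_x(1+d(x,z))^{d_2+\beta_2-b}\le C$. ∎

**Lemma 4.2.** *Fix $A,\delta>0$. Let $w(x,y)\ge0$ be deterministic weights on the pairs in a ball of radius $Ar$, such that $\sum_{x,y}w\le A$ and $\max_x\sum_yw(x,y)\le Ar^{-\delta}$. Then*
$$\mathbf P\Big(\sum_{x,y}w(x,y)\rho(x,y)^b>C\Big)\le Ce^{-r^\theta}.$$

*Proof.* Let $E(x,y,s)$ be $U(x,s)^c\cup U(y,s)^c$ in case (S), and $\{\rho(x,y)>s\}$ in case (L). This event has probability at most $Ce^{-s^\theta}$. It depends on at most $Cs^{d_2}$ pairs, each with an endpoint in $B(x,10s)$. Moreover,
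$$\rho(x,y)^b\le1+\sum_{s\text{ dyadic}}(2s)^b\mathbf 1_{E(x,y,s)}.$$
Outside an event of stretched exponentially small probability, no term with $s>r^\eta$ is present.

The weighted sum $Y$ of the remaining terms has bounded expectation. Changing the state of one pair $e$ changes $Y$ by at most $c_e$, where
$$\max_ec_e\le Cr^{\eta(b+d_2)-\delta},\qquad\sum_ec_e\le Cr^{\eta(b+d_2)}.$$
For small $\eta$ we get $\sum c_e^2\le Cr^{-\delta/2}$. Now apply McDiarmid's inequality [McD], $\mathbf P(Y>\mathbf EY+1)\le\exp(-2/\sum c_e^2)$. ∎

### 4.2. The inequality

**Proposition 4.3.** *Eventually in $(x,r)$, with $B=B(x,r)$, every $u:\mathcal C\to\mathbb R$ satisfies*
$$\operatorname{Osc}(\bar u;B)^2\le C\frac{\Phi(r)}{V(x,r)}\,\mathcal E(u;\kappa B),\tag{4.2}$$
$$\big(|\bar u|_B\big)^2\le\frac C{V(x,r)}\sum_{\mathcal C\cap2B}u^2.\tag{4.3}$$
*In particular, $|\mathcal C\cap B(x,r)|\ge cV(x,r)$ eventually.*

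*Proof.* It suffices to consider integer $r$. We may assume $\rho\le r$ on all pairs in $B(x,r^2)$.

In case (S), apply Cauchy–Schwarz in (3.6) with the factors $\rho^{b/2}$ and $\rho^{-b/2}$. Lemma 4.2 bounds the first resulting sum and Lemma 4.1 bounds the second. This gives (4.2).

In case (L), the same step in (3.7), with Lemma 4.2, gives for all dyadic $\ell\le r$
$$F(\ell)\operatorname{Osc}(u;B)^2\le C\frac{F(r)}{V(x,r)}\sum_{y\in2\kappa B}\ \sum_{z\in B(y,6\ell)}\frac{(u(y)-u(z))^2}{\rho(y,z)^b\,V(y,6\ell)}.$$
Divide by $\psi(\ell)$ and sum over $\ell$. We have
$$\sum_{\ell\ge d(y,z)/6}\frac1{V(y,6\ell)\psi(\ell)}\le CJ(y,z),$$
so (2.2) and Lemma 4.1 give (4.2).

Inequality (4.3) is trivial in case (L). In case (S), Lemma 4.2 bounds the mean of $\rho(\cdot)^b$ on $B$. Also $\sum_B\rho^{-b}\bar u^2\le C\sum_{\mathcal C\cap2B}u^2$, because $d(y,\pi(y))\le\rho(y)$. Cauchy–Schwarz gives (4.3). The last assertion follows by taking $u=1$. ∎

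## 5. Heat kernel estimates on the cluster

Let $\tau_B$ be the exit time of $X$ from $B$, and let $p^B_\omega$ be the kernel of $X$ killed at $\tau_B$. All starting points lie in $\mathcal C$ unless stated otherwise.

### 5.1. Killed kernels and exit times

For a measure $\nu$, put $m_\nu(s)=\Phi(s)\sup_y\nu(B(y,s))/V(y,s)$.

**Lemma 5.1.** *Fix $\eta>0$. Eventually in $(x,R)$ the following holds, where $s_0$ is the dyadic number in $[R^\eta,2R^\eta)$. For every measure $\nu$ on $\mathcal C\cap B(x,R)$, every dyadic $S\ge s_0$ and every finitely supported $u$ on $\mathcal C$,*
$$\|u\|_{L^2(\nu)}\le C\Big(s_0^{d_2}m_\nu(s_0)^{1/2}+\sum_{\substack{s_0\le s\le S\\ s\text{ dyadic}}}m_\nu(s)^{1/2}\Big)\mathcal E(u)^{1/2}+C\Big(\frac{m_\nu(S)}{\Phi(S)}\Big)^{1/2}\|u\|_2.$$

*Proof.* For $y\in\mathcal C$, telescoping the means of $\bar u$ over balls centred at $y$ gives
$$|u(y)|\le V(y,s_0)\operatorname{Osc}(\bar u;B(y,s_0))+C\sum_{s_0<s\le S}\operatorname{Osc}(\bar u;B(y,s))+|\bar u|_{B(y,S)}.$$
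By (4.2) and an exchange of sums, the squared $L^2(\nu)$ norm of $\operatorname{Osc}(\bar u;B(\cdot,s))$ is at most $Cm_\nu(s)\mathcal E(u)$. The last term is handled in the same way using (4.3). ∎

**Proposition 5.2.** *There are $\gamma,K>0$ such that, eventually in $(x,R)$,*
$$\sup_{y,z}p_\omega^{B(x,R)}(t,y,z)\le\frac C{V(x,R)}\Big(\frac{\Phi(R)}t\Big)^\gamma\quad\text{for all }t>0,\tag{5.1}$$
$$E^x\exp\big(-K\tau_{B(x,R)}/\Phi(R)\big)\le\tfrac12.\tag{5.2}$$

*Proof.* We apply Lemma 5.1 twice, with $\eta$ small.

Let $\nu$ be counting measure on a nonempty set $A\subset\mathcal C\cap B(x,R)$, and put $a=|A|/V(x,R)$. Choose a dyadic $S\asymp LRa^{1/(2d_2)}$, where $L$ is a large constant. Then $S\ge cR^{1/2}$ and $m_\nu(s)\le\Phi(s)$. The volume bounds give $m_\nu(S)/\Phi(S)\le CL^{-d_1}$. For small $\eta$ we also have $s_0^{2d_2}\Phi(s_0)\le C\Phi(S)$.

For $u$ supported in $A$, the last term in Lemma 5.1 can thus be absorbed, and
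$$\|u\|_2^2\le C\Phi(S)\mathcal E(u)\le C\Phi(R)\,a^{1/\gamma}\mathcal E(u),\qquad\gamma=2d_2/\alpha_1.$$
A Faber–Krahn inequality $\lambda_1(A)\ge\Lambda|A|^{-1/\gamma}$ for all $A\subset B$ implies that the kernel killed outside $B$ is at most $C(\Lambda t)^{-\gamma}$ [GH, Section 5]. This proves (5.1).

For (5.2), take $\varphi$ from Lemma 3.2. Let $S\asymp R/L$ be dyadic, with a new large constant $L$, and put $\lambda=1/\Phi(S)$ and $\mathcal E_\lambda=\mathcal E+\lambda\langle\cdot,\cdot\rangle$. Let $G_\lambda^B$ be the resolvent of $X$ killed outside $B=B(x,R)$, and put $f=\varphi-\lambda G^B_\lambda\varphi$. Then $f(x)\ge E^xe^{-\lambda\tau_B}$, so it suffices to show $f\le1/2$.

For $v$ supported in $\mathcal C\cap B$ we have $\mathcal E_\lambda(f,v)=\mathcal E(\varphi,v)$. For $k\ge0$, take $v=v_k=(f-k)^+$ and put $A_k=\{f>k\}$. Since $J^\omega\le J$, Cauchy–Schwarz gives
$$\mathcal E_\lambda(v_k)\le\nu_\varphi(A_k).\tag{5.3}$$

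Set $a_k=\nu_\varphi(A_k)\Phi(R)/V(x,R)$, so that $a_0\le C$. For $\nu=\nu_\varphi|_{A_k}$ and $s\le R$,
$$m_\nu(s)\le C\min\{(s/R)^\delta,\ a_k(R/s)^{d_2}\}\le Ca_k^\sigma(s/R)^{\delta/2},\qquad\sigma=\frac\delta{2(\delta+d_2)}.$$
For small $\eta$, $s_0^{2d_2}(s_0/R)^{\delta/2}\to0$ as $R\to\infty$. Given $\varepsilon>0$, Lemma 5.1 and (5.3) therefore yield, for $L$ and $R$ large,
$$(l-k)^2a_l\le\varepsilon a_k^{1+\sigma},\qquad l>k\ge0.$$
If $\varepsilon$ is small, iteration along $k_j=(1-2^{-j})/2$ gives $a_{1/2}=0$. By (5.3), $f\le1/2$. ∎

Let $\zeta_s$ be the time of the first jump longer than $s$. For $s\geq1$ we have $P^x(\zeta_s\le t)\le Ct/\psi(s)$.

**Lemma 5.3.** *Eventually in $(x,R)$, with $\tau=\tau_{B(x,R)}$ and for all $t\ge1$,*
$$P^x(\tau\le t,\ \tau<\zeta_s)\le C\exp\big(Ct/\Phi(s)-cR/s\big)\tag{5.4}$$
*for all $s\ge R^{1/2}$, and in case (S) for all $s\ge1$. Moreover,*
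$$P^x(\tau\le t)\le\Theta(R,t):=C\big(t/\psi(R)\big)^{1/2}+Ce^{-cN(R,Ct)}.\tag{5.5}$$

*Proof.* On $\{\tau<\zeta_s\}$, the chain makes at least $\lfloor R/(2s)\rfloor$ successive exits from balls of radius $s$ by time $\tau$. For $s\ge R^{1/2}$, (5.2) applies to each exit, and (5.4) follows from the strong Markov property.

Now consider case (S) and an integer $s\le R^{1/2}$. Call $z\in M$ *slow* if (5.2) holds at $(z,s)$ for the walk on the cluster of $z$, finite or not. This depends only on the edges meeting $B(z,s)$. It fails with probability at most $Ce^{-s^\theta}$, since a finite cluster lies in $B(z,6\rho(z))$.

Take a maximal $s$-separated net, and join net points at distance at most $3s$. The resulting graph has degree bounded independently of $s$. Call a net point $v$ *good* if all of $B(v,s)$ is slow. These events are independent for points pairwise more than $6s$ apart.

Let $m=\lfloor R/(4s)\rfloor$, and consider self-avoiding net paths of $m$ points starting at a fixed net point nearest to $x$. The probability that one of them has fewer than $m/2$ good points is at most $C^m(Ce^{-s^\theta})^{cm}$. This is at most $e^{-m}$ once $s$ exceeds a constant $s_*$. So eventually there is no such path for any $s\in[s_*,R^{1/2}]$.

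Projecting to the net and erasing loops shows that every path from $x$ out of $B(x,R)$ then visits $cR/s$ slow vertices that are pairwise more than $2s$ apart. Let the walk repeatedly wait for a slow vertex $z$ and then exit $B(z,s)$. At least $cR/s-1$ of these excursions end by time $\tau$, which gives (5.4). The remaining $s\ge1$ are covered by changing constants.

For (5.5), put $s=R/n$. If $1\le n<N(R,C_1t)$ with $C_1$ large, then $n\Phi(s)>C_1t$, so (5.4) gives
$$P^x(\tau\le t)\le Ct/\psi(R/n)+Ce^{-cn}.$$
In case (S), take $n=N(R,C_1t)/2$. In case (L), take the minimum of this number, $(\psi(R)/t)^{1/(2\beta_2)}$ and $R^{1/2}$. If the chosen $n$ is less than $1$, then (5.5) is trivial. ∎

### 5.2. Upper bound

We prove Definition 2.2(2). Let $r=\Phi^{-1}(t)$, $d=d(x,y)$, $R_k=2^kr$ and $B_k=B(x,R_k)$. All statements below hold eventually in $(x,r)$, so we may take $T_x=\Phi(R_x)$. For $s\ge r$, let $p^{[s]}$ be the kernel of $X$ killed at $\zeta_s$. It is symmetric and at most $p_\omega$.

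A path from $x$ to $y$ that leaves $B_k$ must leave $B(x,R_k/4)$ during $[0,t/2]$, or leave $B(y,R_k/4)$ during $[t/2,t]$. Decompose according to the first $B_k$ that contains the whole path. The Markov property at time $t/2$, time reversal and (5.1) give
$$p^{[s]}(t,x,y)\le\frac{C\mathbf 1_{\{d\le r\}}}{V(x,r)}+C\sum_{k\geq0:\,R_{k+1}\ge d}\frac{(R_k/r)^{\gamma\gamma_2}}{V(x,R_k)}\,\Theta_k,\tag{5.6}$$
where
$$\Theta_k=\max_{z\in \mathcal C\cap B_{k+1}}P^z\big(\tau_{B(z,R_k/4)}\le t,\ \tau_{B(z,R_k/4)}<\zeta_s\big).$$
Using (5.4) with $\sqrt{sR_k}$ in place of $s$, we get
$$\Theta_k\le C\exp\big(-c\sqrt{R_k/s}\big).\tag{5.7}$$

Next decompose at the first long jump, as in Meyer's construction (cf. [BGK]). Since $\sum_{z'}p_\omega(t-u,z',y)=1$,
$$p_\omega(t,x,y)-p^{[s]}(t,x,y)\le\frac C{\psi(s)}\int_0^t\sum_z\frac{p^{[s]}(u,x,z)}{V(z,s)}\,du\le\frac{Ct}{V(x,s)\psi(s)}.\tag{5.8}$$
The last step uses (5.7) and volume doubling. With $s=r$, (5.6)–(5.8) give
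$$p_\omega(t,x,y)\le C/V(x,r)\quad\text{for all }y.\tag{5.9}$$

It remains to treat $d\ge mr$, where $m$ is a large constant. In case (S), $p^{[s]}=p_\omega$. By (5.5) and (2.3), the terms of (5.6) satisfy $\Theta_k\le C\exp(-c2^k-cN(d/8,Ct))$. Summing gives the bound.

In case (L), take $s=d/m$. We claim that $\Theta_k\le C\Theta(s,t)^{m/20}$ when $R_{k+1}\ge d$. If $R_k\le s^2$, apply (5.5) to $\lfloor m/16\rfloor$ successive exits from balls of radius $s$. If $R_k>s^2$, then (5.4) with $R_k^{1/2}$ in place of $s$ gives $\Theta_k\le Ce^{-cs}$, whereas $\Theta(s,t)\ge cs^{-\beta_2/2}$.

Inserting the geometric mean of the claim and (5.7) into (5.6), we get
$$p^{[s]}(t,x,y)\le\frac{C(d/r)^{\gamma\gamma_2}}{V(x,d)}\Big[\big(t/\psi(d)\big)^{m/80}+e^{-cN(d/m,Ct)}\Big].$$
By (2.1), $t/\psi(d)\le C(r/d)^{\alpha_1}$. So for large $m$, the first term contributes at most $Ct/(V(x,d)\psi(d))$. In the second term, (2.3) absorbs the power of $d/r$. Adding (5.8) completes the upper bound. ∎

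### 5.3. Lower bound

**Lemma 5.4.** *Let $h=\int_0^\infty e^{-\lambda u}P_uf\,du$ on $\mathcal C$, where $\lambda>0$ and $f\ge0$ is bounded and not identically zero. Then for every ball $B(y,s)$ with $s\geq1$,*
$$\mathcal E(\log h;B(y,s))\le CV(y,s)\big(\lambda+1/\Phi(s)\big).$$

*Proof.* By Lemma 3.2, choose $\varphi$ equal to $1$ on $B(y,s)$ and supported in $B(y,Cs)$, with $\mathcal E(\varphi)\le CV(y,s)/\Phi(s)$. The resolvent equation gives $\mathcal E(h,\varphi^2/h)\ge-\lambda\|\varphi\|_2^2$.

For a pair $z,z'$, put $a=\varphi(z)$, $a'=\varphi(z')$ and $\xi=h(z)/h(z')$. Its contribution to $\mathcal E(h,\varphi^2/h)$ is $J^\omega(z,z')$ times
$$(a-a')^2-(a\xi^{-1/2}-a'\xi^{1/2})^2\le2(a-a')^2-\tfrac12aa'(\log\xi)^2.$$
Here we used $(v-v')^2\ge vv'\log^2(v/v')$ twice. Summing over pairs proves the lemma. ∎

**Proposition 5.5.** *There is $\eta_0>0$ such that, eventually in $(x,r)$,*
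$$p_\omega(\Phi(r),x,y)\ge c/V(x,r)\quad\text{for }y\in\mathcal C\cap B(x,\eta_0r).$$

*Proof.* Let $t=\Phi(r)$, $V=V(x,r)$ and $d(x,y)\le r$. By (5.5), for a constant $K_1$, the chain started near $x$ moves at most $K_1r'$ in time $\Phi(r')$ with probability at least $1/2$, for every $r'\ge r$. Put $B=B(x,2K_1r)$. We draw two consequences.

First, by (5.9), for $z\in\{x,y\}$ the set $A_z=\{z'\in B:p_\omega(t,z,z')\ge c/V\}$ has at least $cV$ points.

Second, if $A\subset\mathcal C\cap B$, $|A|\ge aV$ and $u\le Lt$, then Cauchy–Schwarz gives
$$\langle P_u\mathbf 1_A,\mathbf 1_A\rangle=\|P_{u/2}\mathbf 1_A\|_2^2\ge c(a,L)\,V.\tag{5.10}$$

Let $h=t^{-1}\int_0^\infty e^{-u/t}P_u\mathbf 1_{A_x}\,du\le1$. By (5.10), $h\ge c$ on at least $cV$ points of $B$. By Lemma 5.4 and (4.2), $\operatorname{Osc}(\log\bar h;B)\le C$. Hence $|\log\bar h|_B\le C$, and so $h\ge c$ on half of $A_y$.

It follows that $\langle P_u\mathbf 1_{A_x},\mathbf 1_{A_y}\rangle\ge cV$ for some $u\le Lt$, with $L$ a constant. Thus $P_u\mathbf 1_{A_x}\ge c\mathbf 1_A$ for a set $A\subset A_y$ with $|A|\ge cV$. By (5.10),
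$$\langle P_{Lt}\mathbf 1_{A_x},\mathbf 1_{A_y}\rangle\ge c\langle P_{Lt-u}\mathbf 1_A,\mathbf 1_A\rangle\ge cV.$$
Therefore $p_\omega((L+2)t,x,y)\ge c/V$. Changing $r$ by a bounded factor gives the statement. ∎

**Proofs of Theorems 2.6 and 2.7.** Only Definition 2.2(3) remains. By Proposition 5.5, we may assume $d=d(x,y)>\eta_0r$, where $r=\Phi^{-1}(t)$. Let $\eta=1/(2+d_2)$ and $n_0=N(Ad,t)\wedge d$, where $A$ is a large constant.

*Step 1: $n_0\le d^{1-\eta}$.* Put $n=\lceil n_0\rceil$ and $\ell=\eta_0\Phi^{-1}(t/n)/4$. Since $n_0\Phi(Ad/n_0)\le t$, for large $A$ we have $\ell\ge d/n\ge d^\eta/2$. Place balls of radius $\ell$ at spacing at most $d/n+1$ along a geodesic from $x$ to $y$. The cluster occupies a fixed proportion of each ball, and Proposition 5.5 applies at time $t/n$ between consecutive balls. Chapman–Kolmogorov gives
$$p_\omega(t,x,y)\ge ce^{-Cn_0}/V(x,r).\tag{5.11}$$

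*Step 2: case (L).* Let $\ell=c_1r$, where $c_1$ is so small that $\ell\le d/4$ and $\ell\le\eta_0\Phi^{-1}(t/2)$. By the binomial tail bound, there is $R_{x,y}$ with uniform stretched exponential tails such that, for $\ell\ge R_{x,y}$, each point of $B(x,\ell)$ has at least $pV(y,\ell)/2$ open pairs to $B(y,\ell)$. Take $T_{x,y}=\Phi(C(R_x\vee R_y\vee R_{x,y}))$.

Put $\tau=\tau_{B(x,\ell)}$. The strong Markov property, Proposition 5.5 at $y$ and the Lévy system give
$$p_\omega(t,x,y)\ge\frac c{V(y,\ell)}P^x\big(\tau\le t/2,\ X_\tau\in B(y,\ell)\big)\ge\frac{c\,E^x[\tau\wedge t/2]}{V(x,d)\psi(d)}\ge\frac{ct}{V(x,d)\psi(d)}.$$
The last step is (5.2). If $n_0>d^{1-\eta}$, this term dominates the exponential term of $\mathcal G$. Together with Step 1, this proves Theorem 2.6.

*Step 3: case (S), with $t\ge d$ and $n_0>d^{1-\eta}$.* Here the balls of the chain are too small for all of them to be regular, so we average along the geodesic. Let $s=\lceil d/n_0\rceil\le2d^\eta$ and $n=\lceil d/s\rceil\asymp n_0$. Then $nF(s)\le Ct$. For a large constant $L$, put
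$$\lambda=Ln/t\le L,\qquad h=\int_0^\infty e^{-\lambda u}p_\omega(u,\cdot,y)\,du,\qquad f=\log\bar h.$$
The constants below do not depend on $L$ until $L$ is fixed.

The resolvent equation gives $h(y)\ge c/L$. It also shows that $h$ changes by a factor at most $CL$ along an open edge. By (4.1),
$$|f(z)-f(z')|\le C\sqrt L\,\rho(z,z')^{d_2},\qquad z\sim z'.\tag{5.12}$$

Take $z_0=x,\dots,z_n=y$ on a fixed geodesic, with spacing $s$ except for the last step, and let $B_i=B(z_i,s)$. Let $w_i$ be the weight of Proposition 3.3(i) for $2B_i$, and put
$$W_i=\sum_z\sum_{z'\sim z}w_i(z)\rho(z,z')^b\ge1.$$
Split the right side of (3.6) in two.

- Edges with $\rho\le s$ contribute at most $C\sqrt{LW_i}$. This follows from Cauchy–Schwarz and Lemmas 4.1 and 5.4, since $\lambda F(s)\le CL$.
- For edges with $\rho>s$, the bound $w_i\ge1/|2B_i|$ gives $(F(2s)w_i/|2B_i|)^{1/2}\le C\rho^{\gamma_2}w_i$. By (5.12), these edges contribute at most $C\sqrt L\,W_i$.

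Hence $|f_{B_i}-f_{B_{i+1}}|\le C\sqrt L\,W_i$.

The weight $n^{-1}\sum_iw_i$ has bounded total mass. It is at most $C/n\le Cd^{-1/2}$ pointwise, since the supports have bounded overlap. Lemma 4.2 and a union bound over $y$ and $s$ show that eventually $\sum_iW_i\le Cn$.

We may also assume $\rho\le d^\eta$ on $B(x,3d)$. Then (5.12) bounds $|f(x)-f_{B_0}|$ and $|f(y)-f_{B_n}|$ by $C\sqrt L\,d^{\eta(1+d_2)}\le C\sqrt L\,n$. Altogether,
$$h(x)\ge e^{-C\sqrt L\,n}.$$
Times $u>t$ contribute at most $te^{-Ln}$ to $h(x)$, and $t\le Cd^{\gamma_2}$. Fixing $L$ large, we find $u\le t$ with $p_\omega(u,x,y)\ge e^{-Cn}$. Since $p_\omega(\cdot,x,x)$ is non-increasing,
$$p_\omega(t,x,y)\ge p_\omega(t-u,x,x)\,p_\omega(u,x,y)\ge p_\omega(t,x,x)\,e^{-Cn}.$$
Proposition 5.5 now gives (5.11), which proves Theorem 2.7. ∎

## 6. Proof of Theorem 2.5

**Lemma 6.1.** *Assume $\mathrm{Iso}$. Let $Z$ be a set of at most $k$ edges, where $k\geq1$, and let $\ell=\lceil C_0k^{(1+d_2)/\varepsilon}\rceil$ with $C_0$ large. Call a vertex far if its distance from every endpoint of $Z$ exceeds $\ell$. Then every path of diameter at least $10k\ell$ contains a far vertex. Any two far vertices on a path are joined by a path that avoids $Z$ and stays within $Ck\ell$ of the original one.*

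*Proof.* A path of diameter at least $10k\ell$ contains $2k+1$ points pairwise more than $2\ell$ apart, and one of them is far.

It therefore suffices to join far vertices $y,y'$ with $d(y,y')\le12k\ell$. Let $B=B(y,13k\ell)$, and let $A$ be the component of $y$ in $\kappa B$ after $Z$ is removed. If $y'\notin A$, then $B(y,\ell)\subset A$ and $B(y',\ell)\cap A=\emptyset$. Iso gives $k\ge c\ell^\varepsilon k^{-d_2}$, which is false for large $C_0$. ∎

**(1) ⇒ (2).** Call $y$ *bad* if $U(y,r)$ fails, and *good* otherwise. We claim that there is an integer $D\ge2$ with the following property. If $r$ is large, $R\ge r^D$ and $U(x,R)$ fails, then $B(x,10R)$ contains $r$ bad vertices pairwise more than $18r$ apart.

Suppose there are no such $r$ vertices. Then the set $Z$ of edges meeting bad vertices of $B(x,10R)$ has at most $k=\lceil Cr^{1+d_2}\rceil$ elements. Choose $D$ so that $r$ and all the lengths in Lemma 6.1 are at most $R/100$.

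For good $y$, let $a(y)\in B(y,r)$ be the starting point of a path as in (a). If $y\sim y'$ are both good, then (b) joins $a(y)$ to $a(y')$ in $B(y,6r)$. So every path of good vertices is shadowed by an open path within distance $6r$. We now verify $U(x,R)$.

- A geodesic of length $9R$ from $x$ has far vertices in $B(x,R/2)$ and outside $B(x,8.5R)$. Lemma 6.1 joins them by good vertices. This gives (a).
- Take two vertices of $B(x,2R)$ whose clusters leave $B(x,6R)$. They are joined by open paths in $B(x,3R)$ to far vertices $y_1,y_2$. By (b) at scale $r$, each $y_i$ is joined to $a(y_i)$ in $B(y_i,6r)$. Lemma 6.1, applied to a path through $x$, joins $y_1$ to $y_2$ by good vertices in $B(x,4R)$. This gives (b).

The claim follows.

Let $u(r)=\sup_x\mathbf P(U(x,r)^c)$. Since $U(y,r)$ depends only on edges in $B(y,9r)$, the claim yields
$$u(R)\le\big(CR^{d_2}u(r)\big)^r,\qquad R\ge r^D.$$
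Put $Q=d_2D^2+1$. If $r$ is large and $u(r)\le r^{-Q}$, then for $R\in[r^D,r^{D^2}]$,
$$u(R)\le e^{-r}\le\exp(-R^{1/D^2})\le R^{-Q}.$$
Fix a large integer $r_0$. The event $U(x,r_0)$ holds when all edges of $B(x,9r_0)$ are open, so $u(r_0)\le Cr_0^{d_2}(1-p)$. This is at most $r_0^{-Q}$ for $p$ close to $1$. Induction along $r_{j+1}=r_j^D$ gives $\mathrm{LU}(p)$.

**(2) ⇒ (3)** is Theorem 2.7, and **(3) ⇒ (4)** is clear.

**(4) ⇒ (1).** Let $B=B(x,r)$. For bounded $r$, Iso follows from the connectedness of $B$. For large $r$, put $\ell=r^{1/(2\gamma_2+2d_2)}$. With probability at least $1-Ce^{-r^\theta}$, every $z\in B$ has a point $a(z)\in\mathcal C\cap B(z,\ell)$, and $T_z\le\ell$ for all $z\in2B$. Call this event $E$.

On $E$, for neighbours $z,z'\in B$ and $t=F(3\ell)\le C\sqrt r$, we have $p_\omega(t,a(z),a(z'))\ge c\ell^{-d_2}$. The probability of more than $r$ jumps by time $t$ is at most $e^{-r}$. So $a(z)$ and $a(z')$ are joined by an open path of length at most $r$. Hence all the points $a(z)$, $z\in B$, are joined by open paths in $3B$.

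Let $A\subset M$, $Z=\partial_{3B}A$ and $k=|Z|$. If $k>r^{\theta/2}$, the inequality in Iso holds with $\varepsilon=\theta/2$. Otherwise $(1-p)^k>\mathbf P(E^c)$, so there is a configuration in $E$ in which every edge of $Z$ is closed.

In that configuration, all the points $a(z)$ lie on the same side of $A$. So do all $z\in B$ at distance more than $\ell$ from the endpoints of $Z$. Therefore
$$|A\cap B|\wedge|B\setminus A|\le Ck\ell^{d_2}\le Ckr^{-1/2}|B|,$$
which proves Iso. ∎

## 7. Examples

The first three examples prove Corollary 2.8.

**Example 7.1 (Transient graphs).** Applying (3.2) to $\mathbf 1_A$ gives
$$|A\cap B|\wedge|B\setminus A|\le CF(r)\,|\partial_{\kappa B}A|.$$
Hence $V(x,r)\ge cr^\varepsilon F(r)$ implies Iso. This covers every graph with $V(x,r)\asymp r^{d_f}$ and sub-Gaussian estimates with $d_w<d_f$.

**Example 7.2 (Sierpinski carpets).** Consider a generalized Sierpinski carpet in the sense of [BBKT], with length factor $L$ and $m$ retained cubes. Its pattern is symmetric, is connected through faces, and contains the cubes along the edges of the unit cube. Let $M$ be the set of unit cubes of the unbounded pre-carpet, two cubes being adjacent when they share a face. Volume doubling and $\mathrm{Diff}(F)$ hold by [BB1, BB2]. We check Iso, including in the recurrent cases.

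An *$n$-block* is a copy of the $n$-th stage of the construction, of side $L^n$. Let $b_n$ be the least number with the following property. Any two distinct faces of an $n$-block are joined by a random self-avoiding path whose endpoints are uniform on these faces and which visits each cube with probability at most $b_n$.

Two faces of a $1$-block are joined by two disjoint paths along its edges. Give each of these a small positive probability, and distribute the remaining mass so that the endpoints are uniform. This shows $b_1<1$. Refining a path block by block gives $b_{n+1}\le b_1b_n$.

Let $\beta=b_1\vee\frac12$, and let $\hat f_Q$ be the mean of $f$ over the left face of a block $Q$. The means over two faces of an $n$-block $Q$ differ by at most $\beta^n\sum_Q|\nabla f|$. The means over the touching faces of two adjacent $n$-blocks differ by at most $L^{-n}$ times the sum of $|\nabla f|$ over the edges between them. Hence
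$$|\hat f_Q-\hat f_{Q'}|\le C\beta^n\sum_Q|\nabla f|$$
for each $(n-1)$-block $Q'\subset Q$. Telescoping down to single cubes,
$$\sum_Q|f-\hat f_Q|\le C(m\beta)^n\sum_Q|\nabla f|.$$
A ball of radius $r\asymp L^n$ has volume comparable to $m^n$, and it meets a bounded connected family of $n$-blocks. Taking $f=\mathbf 1_A$ gives Iso with $L^\varepsilon=1/\beta$.

Consequently, for $p$ close to $1$, $x,y\in\mathcal C$ and $t\ge T_x\vee d(x,y)$,
$$p_\omega(t,x,y)\asymp t^{-d_f/d_w}\exp\Big(-a\big(d(x,y)^{d_w}/t\big)^{1/(d_w-1)}\Big),\qquad d_f=\frac{\log m}{\log L},$$
with different constants $a$ in the upper and lower bounds.

**Example 7.3 (Transitive graphs).** By Trofimov's theorem, a transitive graph of polynomial growth is roughly isometric to a Cayley graph of a nilpotent group. So it satisfies volume doubling and $\mathrm{Diff}(r^2)$ [HS, BB2].

Let $p>p_c$. Contreras, Martineau and Tassion [CMT, Proposition 1.3] proved that for large $n$, with probability at least $1-e^{-\sqrt n}$, the ball $B(x,n/10)$ is joined to the boundary of $B(x,n)$, and at most one cluster in $B(x,n/2)$ crosses from $B(x,n/5)$ to its boundary. Taking $n=10r$ gives $\mathrm{LU}(p)$. Theorem 2.7 thus extends Barlow's Gaussian estimates to these graphs throughout the supercritical phase.

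**Example 7.4 (Finitely ramified graphs).** The Sierpinski gasket graph, the Vicsek tree and $\mathbb Z$ satisfy $\mathrm{Diff}(F)$ but not Iso, so their nearest neighbour estimates are unstable for every $p<1$. Theorem 2.6 still applies to them, for every $\psi$ and every $p>0$.
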